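\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\nat}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mg}[1]{#1^{\times}}
\newcommand{\sos}[2]{\mathsf{\Sigma}_{#1}#2}
\newcommand{\w}{\mathsf{w}}
\DeclareMathOperator{\Sq}{\mathsf{Sq}}
\DeclareMathOperator{\Spec}{\mathsf{Spec}}
\DeclareMathOperator{\trdeg}{\mathsf{trdeg}}
\DeclareMathOperator{\res}{\mathsf{res}}
\DeclareMathOperator{\cores}{\mathsf{cor}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
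\newtheorem{lem}[equation]{Lemma}
\newtheorem{qu}[equation]{Question}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\title[Pfister's bound over hereditarily pythagorean fields]{Pfister's bound over henselian and hereditarily pythagorean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11E81, 12D15, 12J10, 14F20}
\keywords{Pythagoras number, level, function field, henselian valuation, hereditarily pythagorean field, Wu formula}

\begin{document}

\begin{abstract}
Let $K$ be a field such that $K(X)$ has Pythagoras number $2$. We prove that $K(X_1,\dots,X_d)$ has Pythagoras number at most $2^d$ for every $d$, and that function fields of curves over $K$ have Pythagoras number at most $3$. This confirms a conjecture of Becher, Daans, Grimm, Manzano Flores and Zaninelli, who had obtained the bound $5$ for curves. The proof combines a Wu formula in \'etale cohomology with a method for lifting bounds on sums of squares from the residue field of a henselian local ring, in any transcendence degree. The same method bounds the Pythagoras number of a finite extension of $\rr(\!(t_0,\dots,t_d)\!)$ by $2^d+1$.
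\end{abstract}

\maketitle

\section{Introduction}

Artin's solution of Hilbert's 17th Problem \cite{Art27} shows that a rational function over $\rr$ without negative values is a sum of squares. It does not say how many squares are needed. Forty years later, Pfister \cite{Pfi67} found that $2^d$ squares suffice for a function in $d$ variables. Cassels, Ellison and Pfister \cite{CEP71} showed that this is optimal for $d=2$. For larger $d$ it is still the best bound known.

The \emph{Pythagoras number} $p(K)$ of a field $K$ is the least $m\in\nat\cup\{\infty\}$ such that $m$ terms suffice to write any sum of squares in $K$. The \emph{level} $s(K)$ is the least number of squares with sum $-1$, and $K$ is \emph{real} if $s(K)=\infty$. Thus Pfister's theorem reads $p(\rr(X_1,\dots,X_d))\leq 2^d$.

In one variable, this inequality holds over many other fields. By a theorem of Becker \cite{Bec78}, a real field $K$ satisfies $p(K(X))=2$ exactly when it is \emph{hereditarily pythagorean}, that is, when all its finite real extensions have Pythagoras number $1$. Examples are the fields $\rr(\!(t_1)\!)\dots(\!(t_r)\!)$ and the intersections of two real closed subfields of $\overline{\qq}$. One may ask whether the first case of Pfister's inequality forces all the others.

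\begin{qu}\label{Q:main}
Does $p(K(X))\leq 2$ imply that $p(K(X_1,\dots,X_d))\leq 2^d$ for all $d$?
\end{qu}

For $d=2$, the question is whether $p(F)\leq 3$ for all function fields in one variable $F/K$. This was proved for $K=\rr(\!(t_1)\!)\dots(\!(t_r)\!)$ in \cite{BGV14}. For general $K$, Becher, Daans, Grimm, Manzano Flores and Zaninelli \cite[Theorem~1.6]{BDGMZ} obtained $p(F)\leq 5$ and $p(K(X,Y))\leq 8$, and they conjectured that the correct bounds are $3$ and $4$. For $d\geq 3$, their bound \cite[Theorem~6.8]{BDGMZ} grows with the number of square classes of $K$. We answer Question~\ref{Q:main} for all $d$.

\begin{thm}[Theorem~\ref{T:hp}, Remark~\ref{R:sharp}]\label{T:A}
Assume that $p(K(X))\leq 2$ and let $d\geq 1$. Then
\[p(K(X_1,\dots,X_d))\leq 2^d,\]
and $p(F)<2^{d+1}$ for every extension $F/K$ of transcendence degree $d$. In particular, $p(K(X,Y))\leq 4$, and $p(F)\leq 3$ for every function field in one variable $F/K$. The last two bounds are optimal.
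\end{thm}

The bound $5$ was deduced in \cite{BDGMZ} from the main theorem of that article, which compares function fields of curves over a henselian valued field $(K,v)$ with those over the residue field $Kv$. Its proof rests on Mehmeti's local-global principle \cite{Meh19}, which is specific to curves. By a different method we obtain comparison theorems in every transcendence degree.

\begin{thm}[Corollary~\ref{C:level}]\label{T:B}
Let $v$ be a henselian valuation on $K$ of residue characteristic different from $2$, and let $1\leq d\leq n$. Then $p(K(X_1,\dots,X_d))\leq 2^n$ if and only if $p(Kv(X_1,\dots,X_d))\leq 2^n$.
\end{thm}

The cases $d\leq 2$ are \cite[Cor.~1.5]{BDGMZ}. The condition $d\leq n$ is superfluous for $d\leq 3$. It is superfluous for all $d$ if Pfister's bound is optimal over every real closed field.

\begin{thm}[Theorem~\ref{T:transfer}]\label{T:C}
Let $v$, $d$ and $n$ be as in Theorem~\ref{T:B}, and let $2^n<N<2^{n+1}$. Assume that $p(Kv(X_1,\dots,X_d))\leq 2^n$ or that $N=2^{n+1}-1$. Then $p(F)\leq N$ for all $F/K$ of transcendence degree at most $d$ if and only if $p(E)\leq N$ for all $E/Kv$ of transcendence degree at most $d$.
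\end{thm}

For $d=1$ this equivalence holds without the additional assumption, by \cite[Theorem~1.4]{BDGMZ}. We have not been able to remove the assumption for $d\geq 2$.

The arguments apply equally to noetherian henselian local domains, where they have the following consequences.

\begin{thm}[Corollaries~\ref{C:noeth} and \ref{C:power}]\label{T:D}\quad
\begin{enumerate}[$(a)$]
\item For $d\geq 1$, every finite extension $F$ of $\rr(\!(t_0,\dots,t_d)\!)$ satisfies $p(F)\leq 2^d+1$.
\item For $d\geq 3$, one has $p(\qq(\!(t_1,\dots,t_d)\!))\leq 2^d$.
\end{enumerate}
\end{thm}

Part $(a)$ answers a question of Becher and Zaninelli \cite[Question~1.1]{BZ24}; the case $d=1$ is due to Hu \cite{Hu15}. Part $(b)$ is a conjecture recorded in the introduction of \cite{Ben20}; the case $d=3$ is due to Hu \cite{Hu17}. The best general bounds so far were $2^{d+1}-1$ and $2^{d+1}$, respectively, both obtained by Benoist \cite[Theorem~0.2]{Ben20}.

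Following \cite{Ben20}, we apply proper base change to a model over the henselian ring. Benoist then uses a bound on the cohomological dimension of the residue field. In its place, we factor a power of the class of $-1$ into classes of degree one, each of which vanishes on one stratum of the closed fibre. The strata are produced in Section~\ref{S:level} from a splitting theorem for quadratic forms over rings, proved in Section~\ref{S:split}. Section~\ref{S:pyth} passes from levels to Pythagoras numbers.

As in \cite{BDGMZ}, a theorem of Br\"ocker \cite{Bro76} then reduces Theorem~\ref{T:A} to base fields with at most two orderings. The case of two orderings was open even for curves \cite[Question~6.16]{BDGMZ}. We settle it in Section~\ref{S:Wu} by means of a Wu formula. The use of Wu relations to bound levels goes back to Benoist and Wittenberg \cite{BW24}, who work over real closed fields; arithmetic Wu formulas are studied in \cite{CSZ26}.

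\section{Preliminaries}

All fields have characteristic different from $2$. For $x,y\in R^m$, with $R$ a commutative ring, we write $x\cdot y=\sum x_iy_i$ and $|x|^2=x\cdot x$. The set of sums of $m$ squares in a field $F$ is denoted by $\sos{m}{F}$.

We use the following results of Pfister without further mention; see \cite[Chap.~X and XI]{Lam05}. The nonzero elements of $\sos{2^n}{F}$ form a group. The form $2^n\times\langle 1\rangle$ is isotropic if and only if $s(F)<2^n$, and then it is hyperbolic. If $F$ is nonreal, then $s(F)$ is a power of $2$ and $s(F)\leq p(F)\leq s(F)+1=p(F(X))$.

We write $H^i(X)$ for \'etale cohomology with coefficients in $\zz/2$, and $(a)\in H^1(X)$ for the Kummer class of a unit $a$. We set $\omega=(-1)$. The next statement is a consequence of the Milnor Conjecture \cite{Voe03}; see \cite[Prop.~2.1]{Ben20}.

\begin{prop}\label{P:symbol}
For $a\in\mg{F}$ and $n\in\nat$, one has $a\in\sos{2^n}{F}$ if and only if $\omega^n(a)=0$ in $H^{n+1}(F)$.
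\end{prop}

\begin{prop}[{\cite[Prop.~2.2]{BDGMZ}}]\label{P:residue}
Let $v$ be a valuation on $K$. Then $p(Kv)\leq p(K)$. If $v$ is henselian of residue characteristic different from $2$, then $s(K)=s(Kv)$, and if moreover $K$ is real, then $p(K)=p(Kv)$.
\end{prop}

For $d\in\nat$ we set
\begin{align*}
s_d(K)&=\sup\{s(F)\mid F\text{ nonreal},\ \trdeg(F/K)\leq d\},\\
p_d(K)&=\sup\{p(F)\mid \trdeg(F/K)\leq d\}.
\end{align*}
Both suprema can be computed on finitely generated extensions of transcendence degree exactly $d$, because adjoining a variable preserves the level and does not decrease the Pythagoras number.

\begin{prop}\label{P:Pfister}
For $d,n\in\nat$, one has $s_d(K)\leq 2^n$ if and only if $p(K(X_0,\dots,X_d))\leq 2^{n+1}$. For $n\geq 1$, this is also equivalent to $p_d(K)<2^{n+1}$.
\end{prop}
\begin{proof}
Let $E$ be a field. By a theorem of Pfister, Becher and Van Geel \cite[Theorem~2.4]{BDGMZ}, we have $p(E(X))\leq 2^{n+1}$ if and only if all finite nonreal extensions of $E$ have level at most $2^n$, and this implies $p(E)<2^{n+1}$ if $E$ is real. Taking $E=K(X_1,\dots,X_d)$ gives the first equivalence. The second follows by letting $E$ range over all extensions of transcendence degree at most $d$, using that $s(E)\leq p(E)\leq s(E)+1$ for nonreal $E$.
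\end{proof}

\begin{lem}\label{L:easy}
Let $v$ be a valuation on $K$ of residue characteristic $0$. Then $p_d(Kv)\leq p_d(K)$ and $s_d(Kv)\leq s_d(K)$ for all $d\in\nat$.
\end{lem}
\begin{proof}
The Gauss extension of $v$ to $K(X_1,\dots,X_d)$ has residue field $Kv(X_1,\dots,X_d)$. Lifting the minimal polynomial of a primitive element, one realises each finite extension of the latter field as the residue field of a finite extension of the former. Now apply Propositions~\ref{P:residue} and~\ref{P:Pfister}.
\end{proof}

\begin{lem}\label{L:cup}
Let $X$ be a scheme and $Z\subseteq X$ a closed subscheme. Let $\mc{G}$ and $\mc{G}'$ be bounded below complexes of \'etale sheaves of $\zz/2$-modules on $X$. If $\alpha\in H^a(X,\mc{G})$ vanishes on $X\setminus Z$ and $\beta\in H^b(X,\mc{G}')$ vanishes on $Z$, then $\alpha\beta=0$ in $H^{a+b}(X,\mc{G}\otimes\mc{G}')$.
\end{lem}
\begin{proof}
Let $i$ and $j$ be the inclusions of $Z$ and of $X\setminus Z$. Then $\alpha$ comes from the cohomology of $i_*Ri^!\mc{G}$, and $\beta$ from that of $j_!j^*\mc{G}'$. The tensor product of these two complexes is zero.
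\end{proof}

\section{Isotropic vectors over noetherian rings}\label{S:split}

The aim of this section is Theorem~\ref{T:split}. It belongs to the classical stability theory of quadratic modules (compare \cite{Roy68} and \cite{Oja82}), and no novelty is claimed for it. We give a proof because we need it for singular rings. Throughout, $2$ is invertible, and a vector is \emph{unimodular} if its coordinates generate the unit ideal.

\begin{lem}\label{L:Kronecker}
Let $S$ be a noetherian ring, $J$ an ideal of $S$ and $c_1,\dots,c_m\in S$, where $m>\dim S$. There exist $c_i'\in c_i+J$ such that $(c_1',\dots,c_m')$ and $(c_1,\dots,c_m)+J$ have the same radical.
\end{lem}
\begin{proof}
Suppose that $c_1',\dots,c_{i-1}'$ have been chosen. Consider the minimal primes over $(c_1',\dots,c_{i-1}')$ that do not contain $J$. By prime avoidance, some $j\in J$ lies in exactly those of them that do not contain $c_i$. Then $c_i'=c_i+j$ lies in none of them. By induction, a prime containing $c_1',\dots,c_i'$ but not $J$ has height at least $i$. For $i=m$ there is no such prime.
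\end{proof}

Let $q'$ be a nondegenerate quadratic form on $S^t$. We write the vectors of $S^{2r+t}$ as $x=\sum a_ie_i+\sum b_if_i+z$, with $1\leq i\leq r$ and $z\in S^t$, and we consider
\[q(x)=a_1b_1+\dots+a_rb_r+q'(z).\]
Let $B(x,y)=q(x+y)-q(x)-q(y)$. For $e\in\{e_i,f_i\}$ and $y$ orthogonal to $e_i$ and $f_i$, the \emph{Eichler transformation}
\[E(e,y)\colon x\longmapsto x+B(x,e)y-B(x,y)e-q(y)B(x,e)e\]
is an isometry of $q$ with inverse $E(e,-y)$.

\begin{lem}\label{L:transitive}
If $S$ is noetherian and $r\geq\dim S+2$, then every unimodular $x$ with $q(x)=0$ is the image of $e_r$ under a product of Eichler transformations.
\end{lem}
\begin{proof}
For $i\neq j$, $\lambda\in S$ and $y\in S^t$, we have the following operations on $x$.
\begin{enumerate}
\item $E(e_i,y)$: \ $a_i\mapsto a_i-B(z,y)-q(y)b_i$ \ and \ $z\mapsto z+b_iy$.
\item $E(f_j,\lambda e_i)$: \ $a_i\mapsto a_i+\lambda a_j$ \ and \ $b_j\mapsto b_j-\lambda b_i$.
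\item $E(e_j,\lambda e_i)$: \ $a_i\mapsto a_i+\lambda b_j$ \ and \ $a_j\mapsto a_j-\lambda b_i$.
\end{enumerate}
Modulo $(b_1,\dots,b_r)$, the operations (1) add to the $a_i$ arbitrary linear combinations of the coordinates of $z$. By Lemma~\ref{L:Kronecker}, we may thus assume that $(a_1,\dots,a_r,b_1,\dots,b_r)$ is unimodular.

The operations (2) preserve the ideal $I=(a_1,\dots,a_r)$. Using them and Lemma~\ref{L:Kronecker}, we make $(b_1,\dots,b_{r-1})$ unimodular modulo $I$. After further such operations we have $(b_1,\dots,b_r)\equiv(0,\dots,0,1)$ modulo $I$.

Next we add multiples of $a_r$ to $a_1,\dots,a_{r-1}$ so that these generate an ideal with the same radical as $I$. This preserves the congruence, so $(a_1,\dots,a_{r-1},b_r)$ is now unimodular. By (3) with $j=r$ and Lemma~\ref{L:Kronecker}, we make $(a_1,\dots,a_{r-1})$ unimodular, and by (2) we reach $a_r=1$.

As $q(x)=0$, we then have $x=e_r+y-q(y)f_r=E(f_r,y)e_r$ for some $y$ orthogonal to $e_r$ and $f_r$.
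\end{proof}

\begin{thm}\label{T:split}
Let $R$ be a noetherian ring and $r>\dim R$. Let $q$ be a nondegenerate quadratic form on $R^N$ whose Witt index is at least $r$ over the residue field of every prime ideal. Then $q(x)=0$ for some unimodular $x\in R^N$.
\end{thm}
\begin{proof}
If $B(x,y)=1$, then $q(x-q(x)y)=q(x)^2q(y)$. Hence unimodular isotropic vectors lift modulo nilpotent ideals, and from a quotient to the corresponding adic completion. In particular, we may assume that $R$ is reduced. We argue by induction on $\dim R$.

There is a non-zero-divisor $s\in R$ such that $q$ has the shape considered above over $R_s$. If $s$ is a unit, we are done. Otherwise $\dim R/sR<\dim R$. The induction hypothesis then provides a unimodular isotropic vector $x$ over the $s$-adic completion $\hat R$.

We have $\dim\hat R\leq\dim R$, and $s$ lies in every maximal ideal of $\hat R$. So $\dim\hat R_s\leq r-2$, and Lemma~\ref{L:transitive} applies to $\hat R_s$. It yields $x=\Phi(y)$, where $y$ is a tuple over $\hat R_s$ and $\Phi$ is a polynomial map defined over $R_s$, namely a product of Eichler transformations with variable parameters applied to $e_r$. All values of $\Phi$ are unimodular and isotropic.

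Since $\hat R_s=R_s+s^M\hat R$ for all $M$, there is a tuple $y'$ over $R_s$ with $\Phi(y')-x\in s\hat R^N$. Now $s$ is a non-zero-divisor of $\hat R$ and $R/s^MR=\hat R/s^M\hat R$ for all $M$. So an element of $R_s$ whose image lies in $\hat R$ belongs to $R$. Hence $\Phi(y')\in R^N$. This vector is isotropic, and it is unimodular over $R_s$ and over $R/sR$, hence over $R$.
\end{proof}

\section{The level of function fields over a henselian ring}\label{S:level}

Let $A$ be a henselian local domain with fraction field $K$ and residue field $k$ of characteristic $0$. Let $F/K$ be a finitely generated extension. We consider two situations.
\begin{itemize}
\item[(V)] $A$ is a valuation ring, and $d=\trdeg(F/K)$.
\item[(N)] $A$ is noetherian and not a field, and $d=\dim A-1+\trdeg(F/K)$.
\end{itemize}
Let $\mc{V}(F)$ be the set of valuations on $F$, up to equivalence, whose valuation ring dominates $A$. For $w\in\mc{V}(F)$ we have $\trdeg(Fw/k)\leq d$, by the dimension inequality \cite[Theorem~3.4.3]{EP05} combined, in situation (N), with Abhyankar's inequality \cite[Theorem~1]{Abh56}.

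Let $x_0=1,x_1,\dots,x_M$ generate $F/K$. The closure $\mc{X}$ of the point $(x_0:\ldots:x_M)$ in $\pp^M_A$ is an integral scheme with function field $F$. We call it a \emph{model} and denote its reduced closed fibre by $Y$. The points of $Y$ are precisely the centres of the valuations in $\mc{V}(F)$, so $\dim Y\leq d$. If $F$ is nonreal, we can enlarge the system of generators so that $\sum x_i^2=0$. Then the residue field $\kappa(y)$ is nonreal for every $y\in Y$.

We say that $a\in\mg{F}$ is \emph{trivial on} a subset $U\subseteq Y$ if $w(a-1)>0$ for all $w\in\mc{V}(F)$ with centre in $U$. The following lemma is an \'etale version of the cup length argument of Lusternik and Schnirelmann.

\begin{lem}\label{L:LS}
Let $Y=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_n=\emptyset$ be closed subsets. For $1\leq i\leq n$, let $a_i\in\mg{F}$ be trivial on $Z_{i-1}\setminus Z_i$. Then $(a_1)\cdots(a_n)=0$ in $H^n(F)$.
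\end{lem}
\begin{proof}
Let $\mc{X}'$ be the normalisation of $\mc{X}$, and let $Z_i'$ be the reduced preimage of $Z_i$ in $\mc{X}'$. For every bounded below complex $\mc{G}$ of sheaves of $\zz/2$-modules, restriction gives an isomorphism
\begin{equation}\label{E:pbc}
H^*(\mc{X}',\mc{G})\simeq H^*(Z_0',\mc{G}).
\end{equation}
This is proper base change for $\mc{X}$ over the henselian ring $A$ \cite[XII, 5.5]{SGA4}, together with the fact that direct image along an integral morphism is exact and commutes with base change \cite[VIII, 5.6]{SGA4}.

Let $j_i\colon\mc{U}_i\to\mc{X}'$ be the inclusion of the open set on which $a_i$ is a unit. Set $\mc{G}_i=Rj_{i*}\zz/2$ and $\xi_i=(a_i)\in H^1(\mc{U}_i)=H^1(\mc{X}',\mc{G}_i)$. A normal local domain is the intersection of the valuation rings that dominate it. Hence $Z_{i-1}'\setminus Z_i'$ is contained in $\mc{U}_i$, and $a_i$ restricts to $1$ on it. So $\xi_i$ vanishes on $Z_{i-1}'\setminus Z_i'$.

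By Lemma~\ref{L:cup} and descending induction on $i$, the product $\xi_i\cdots\xi_n$ vanishes on $Z_{i-1}'$. By \eqref{E:pbc}, we get $\xi_1\cdots\xi_n=0$ in $H^n(\mc{X}',\mc{G}_1\otimes\dots\otimes\mc{G}_n)$. Restricting to the generic point gives the statement.
\end{proof}

The next proposition lowers the dimension and the level simultaneously. Inductions of this type occur in Mah\'e's work on levels of rings \cite{Mah90}.

\begin{prop}\label{P:factor}
Let $n\in\nat$. Let $Z\subseteq Y$ be closed with $\dim Z<n$ and $s(\kappa(z))<2^n$ for all $z\in Z$. There exist closed subsets $Z=Z_0\supseteq\dots\supseteq Z_n=\emptyset$ and elements $a_i\in\mg{F}$, trivial on $Z_{i-1}\setminus Z_i$, such that $\omega^n=(a_1)\cdots(a_n)$ in $H^n(F)$.
\end{prop}
\begin{proof}
We use induction on $n$. If $Z$ is empty, as it must be for $n=0$, we take $a_i=-1$. Otherwise we set $m=2^{n-1}$, so that $\dim Z<n\leq m$.

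Let $\ell$ be a general $m$-tuple of linear forms over $k$. Then $\ell$ has no zero on $Z$, and $b=|\ell|^2$ does not vanish identically on any component of $Z$. So $Z\setminus\{b=0\}$ is dense in $Z$, and it is affine, say equal to $\Spec R$ with $R$ reduced.

The form $2m\times\langle 1\rangle$ is hyperbolic at every point of $Z$. By Theorem~\ref{T:split}, there is a unimodular vector $(u_0,v_0)\in R^m\times R^m$ with $|u_0|^2+|v_0|^2=0$. We may assume that $|v_0|^2$ is nonzero at every generic point of $Z$. This is automatic for $m=1$. For $m\geq 2$ it holds after applying a general element of $\mathrm{SO}_{2m}(\qq)$. Indeed, these elements are Zariski dense in $\mathrm{SO}_{2m}$, and over an algebraically closed field this group is transitive on nonzero isotropic vectors.

For large $e$, the tuples $b^eu_0$ and $b^ev_0$ are given by forms of degree $2e$ over $k$. Lift them to tuples $u$ and $v$ of forms over $A$, and set
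\[a_1=-|u|^2/|v|^2,\qquad Z_1=Z\cap\{|v|^2=0\}.\]
Then $Z_1$ is nowhere dense in $Z$, and $a_1$ is regular with value $1$ at every point of $Z\setminus Z_1$. In particular $a_1\in\mg{F}$. As $-a_1\in\sos{m}{F}$, Proposition~\ref{P:symbol} gives $\omega^n=(a_1)\omega^{n-1}$.

Let $z\in Z_1$. If $b(z)=0$, then $\ell(z)$ is a nonzero isotropic vector of $m\times\langle 1\rangle$. If $b(z)\neq 0$, then $|u_0(z)|^2=|v_0(z)|^2=0$, and one of the vectors $u_0(z)$, $v_0(z)$ is nonzero. In both cases $s(\kappa(z))<2^{n-1}$. Since $\dim Z_1<n-1$, we conclude by the induction hypothesis applied to $Z_1$.
\end{proof}

\begin{thm}\label{T:level}
If $F$ is nonreal, then $s(F)\leq\max\{2^d,s_d(k)\}$.
\end{thm}
\begin{proof}
We may assume that the maximum is finite, say equal to $2^n$. Choose a model for which all points of $Y$ have nonreal residue fields. Then $\dim Y<n+1$ and $s(\kappa(y))<2^{n+1}$ for all $y\in Y$. Proposition~\ref{P:factor} and Lemma~\ref{L:LS} give $\omega^{n+1}=0$ in $H^{n+1}(F)$. So $s(F)\leq 2^n$, by Proposition~\ref{P:symbol}.
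\end{proof}

\begin{cor}\label{C:level}
Let $v$ be a henselian valuation on a field $K$, of residue characteristic different from $2$. Then, for all $d\in\nat$,
\[s_d(Kv)\leq s_d(K)\leq\max\{2^d,s_d(Kv)\}.\]
For $1\leq d\leq n$, one has $p(K(X_1,\dots,X_d))\leq 2^n$ if and only if $p(Kv(X_1,\dots,X_d))\leq 2^n$.
\end{cor}
\begin{proof}
If $Kv$ is nonreal, then $s_d(K)=s(K)=s(Kv)=s_d(Kv)$. Otherwise $Kv$ has characteristic $0$, and the inequalities follow from Lemma~\ref{L:easy} and Theorem~\ref{T:level}. The last claim follows from the inequalities for $s_{d-1}$ and Proposition~\ref{P:Pfister}.
\end{proof}

\begin{rem}
For nonreal $K$, the proof shows that the condition $d\leq n$ is not needed. For real $K$ one has $p(K(X,Y))\geq 4$ (see the proof of \cite[Cor.~5.4]{BDGMZ}), and therefore $p(K(X,Y,Z))\geq 5$, by Cassels' theorem that $p(E(X))>p(E)$ for real fields $E$ with $p(E)<\infty$. So the equivalence holds for all $n$ when $d\leq 3$.
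\end{rem}

\section{The Pythagoras number of function fields}\label{S:pyth}

We keep the notation of Section~\ref{S:level}. In situation (V) we now assume that $A$ has rank $1$. Up to Corollary~\ref{C:pyth}, we fix an integer $n$ with
\begin{equation}\label{E:hyp}
1\leq d\leq n\qquad\text{and}\qquad s_{d-1}(k)<2^n,
\end{equation}
and we set $m=2^n$. We will characterise the sums of $m$ squares in $F$ by local conditions, and then subtract further squares so as to meet these conditions. This strategy is due to Pourchet \cite{Pou71}; it is also followed in \cite{BZ24} and \cite{Ben25}.

Let $\Omega(F)=\{w\in\mc{V}(F)\mid\trdeg(Fw/k)=d\}$. By the inequalities quoted in Section~\ref{S:level}, these valuations have rank $1$. So they are pairwise independent, and weak approximation applies to any finite set of them. We write $F^w$ for the completion, and we recall that its nonzero squares form an open subset.

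A point $\eta\in Y$ with $\trdeg(\kappa(\eta)/k)=d$ is the centre of only finitely many valuations. In situation (V), they all extend one Gauss valuation on a rational function field over which $F$ is finite. In situation (N), the local ring of $\mc{X}$ at $\eta$ is noetherian of dimension $1$ \cite[Theorem~15.5]{Mat89}, and the Krull--Akizuki Theorem applies.

\begin{lem}\label{L:nonreal}
Assume that $F$ is nonreal. There is a finite set $S\subseteq\Omega(F)$ such that every $h\in\mg{F}$ lying in $\sos{m}{F^w}$ for all $w\in S$ lies in $\sos{m}{F}$.
\end{lem}
\begin{proof}
Choose a model for which all points of $Y$ have nonreal residue fields. Let $S$ be the set of valuations centred at the generic points of the $d$-dimensional components of $Y$. Given $h$ as in the statement, weak approximation provides $x\in F^m$ such that $a=|x|^2/h$ is nonzero and $w(a-1)>0$ for all $w\in S$.

Let $\Gamma\subseteq\mc{X}\times\pp^1$ be the closure of the graph of $a$. The points of the closed fibre of $\Gamma$ at which $a\neq 1$ project onto a constructible subset of $Y$. As every point of $\Gamma$ is the centre of a valuation, this subset contains none of the generic points above. Its closure $Z$ therefore has dimension less than $d$, and $a$ is trivial on $Y\setminus Z$.

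By \eqref{E:hyp}, Proposition~\ref{P:factor} applies to $Z$. Lemma~\ref{L:LS} then gives $(a)\omega^n=0$. Hence $a\in\sos{m}{F}$, and so $h\in\sos{m}{F}$.
\end{proof}

We pass to real fields by taking norms. The computation in the next proof is the one behind the norm principle of Elman and Lam \cite{EL76}. For $h\in\mg{F}$, set
\[\mc{B}(h)=\{w\in\Omega(F)\mid h\notin\sos{m}{F^w}\}.\]

\begin{lem}\label{L:norm}
Assume that $F$ is real, and let $F'/F$ be a nonreal quadratic extension. There is a finite set $S\subseteq\Omega(F)$ such that the following hold for every norm $h\in\mg{F}$ of $F'/F$.
\begin{enumerate}[$(a)$]
\item If $\mc{B}(h)\cap S=\emptyset$, then $h\in\sos{m}{F}$.
\item $\mc{B}(h)\subseteq S$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $S$ consist of the restrictions to $F$ of the valuations given by Lemma~\ref{L:nonreal} for $F'$. Let $h$ be the norm of $z\in F'$.

$(a)$ We may assume that $z\notin F$. Then $z^2=2\alpha z-h$ for some $\alpha\in F$. With $e=(1,0,\dots,0)$ and $y\in F^m$, we have
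\[|y+ze|^2=(|y|^2-h)+cz,\qquad\text{where }c=2(y_1+\alpha).\]
For $w\in S$, write $h=|y^w|^2$ with $y^w\in(F^w)^m$. After permuting the coordinates and changing a sign, we have $y^w_1\neq-\alpha$. Choose $y\in F^m$ with $c\neq 0$ and close to $y^w$ for all $w\in S$. Then $|y+ze|^2/cz$ is a nonzero square in the completion of $F'$ at each valuation above $S$. By Lemma~\ref{L:nonreal}, there exist $u,u'\in F^m$ with
\[cz=|u+zu'|^2=(|u|^2-h|u'|^2)+2(u\cdot u'+\alpha|u'|^2)z.\]
Comparing coefficients gives $u'\neq 0$ and $|u|^2=h|u'|^2$. As $F$ is real, $|u'|^2\neq 0$, whence $h\in\sos{m}{F}$.

$(b)$ Let $w\in\Omega(F)\setminus S$. Choose $z'\in\mg{F'}$ close to $z$ above $w$ and close to $1$ above $S$. Its norm $h'$ lies in $\sos{m}{F}$ by $(a)$, and $h/h'$ is a square in $F^w$. So $w\notin\mc{B}(h)$.
\end{proof}

\begin{thm}\label{T:pyth}
Assume that $F$ is real. Let $N\geq 2^n$ be such that $p(F^w)\leq N$ for all $w\in\Omega(F)$. Then $p(F)\leq N$.
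\end{thm}
\begin{proof}
Increasing $n$ preserves \eqref{E:hyp}, so we may assume that $N=m+r$ with $0\leq r<m$. Every nonzero sum of squares $f\in F$ is the norm of $\sqrt{-f}$ in the nonreal extension $F(\sqrt{-f})$. By Lemma~\ref{L:norm}, the set $\mc{B}(f)$ is finite, and $f\in\sos{m}{F}$ if it is empty. We fix such an $f$ with $\mc{B}(f)\neq\emptyset$ and show that $f\in\sos{N}{F}$.

For $w\in\mc{B}(f)$, write $f=|g^w|^2+|y^w|^2$ with $g^w\in(F^w)^r$ and $y^w\in(F^w)^m$. Here $|y^w|^2\neq 0$, because $r<m$. Choose $M\geq N$ with $f\in\sos{M}{F}$. The smooth quadric $|x|^2=f$ in $M$ variables has an $F$-point, so it satisfies weak approximation. We approximate the points $(g^w,y^w,0,\dots,0)$ by an $F$-point and call its first $r$ coordinates $g$. Then $f'=f-|g|^2$ is a nonzero sum of squares in $F$, and $\mc{B}(f')\cap\mc{B}(f)=\emptyset$.

Let $S$ be the set given by Lemma~\ref{L:norm} for $F'=F(\sqrt{-ff'})$. Choose $(\gamma,\delta)\in F^2$ with $\gamma^2+\delta^2=1$, close to $(0,1)$ at $\mc{B}(f)$ and close to $(1,0)$ at $S\setminus\mc{B}(f)$. Set
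\[h=\gamma^2f+\delta^2f'=f-|\delta g|^2.\]
This is a nonzero sum of squares. Since $fh=(\gamma f)^2+\delta^2ff'$ is a norm of $F'/F$, we have $\mc{B}(h)\subseteq\mc{B}(f)\cup S$. But $h$ is close to $f'$ at $\mc{B}(f)$ and close to $f$ at $S\setminus\mc{B}(f)$. Hence $\mc{B}(h)=\emptyset$. Therefore $h\in\sos{m}{F}$ and $f=h+|\delta g|^2\in\sos{N}{F}$.
\end{proof}

\begin{cor}\label{C:pyth}
If $2^n<N<2^{n+1}$ and $p_d(k)\leq N$, then $p(F)\leq N$.
\end{cor}
\begin{proof}
We have $s_d(k)\leq 2^n$. If $F$ is nonreal, then $p(F)\leq 2^n+1\leq N$, by Theorem~\ref{T:level}. If $F$ is real, we apply Theorem~\ref{T:pyth}. Indeed, by Proposition~\ref{P:residue}, each $w\in\Omega(F)$ satisfies $p(F^w)=p(Fw)\leq N$ or $p(F^w)\leq s(Fw)+1\leq N$.
\end{proof}

We now drop the restriction on the rank, in the same way as in \cite[Theorem~5.8]{BDGMZ}.

\begin{thm}\label{T:transfer}
Let $v$ be a henselian valuation on a field $K$, of residue characteristic different from $2$. Let $1\leq d\leq n$ and $2^n<N<2^{n+1}$. Assume that $p(Kv(X_1,\dots,X_d))\leq 2^n$ or that $N=2^{n+1}-1$. Then $p_d(K)\leq N$ if and only if $p_d(Kv)\leq N$.
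\end{thm}
\begin{proof}
If $Kv$ is nonreal, then $p_d(K)=s(K)+1=p_d(Kv)$. For $N=2^{n+1}-1$, the statement follows from Corollary~\ref{C:level} and Proposition~\ref{P:Pfister}. So assume that $Kv$ is real and $p(Kv(X_1,\dots,X_d))\leq 2^n$, that is, $s_{d-1}(Kv)<2^n$. By Lemma~\ref{L:easy}, it suffices to show that $p_d(Kv)\leq N$ implies $p_d(K)\leq N$.

In rank $1$ this is Corollary~\ref{C:pyth}. A henselian valuation of finite rank greater than $1$ is composed of a henselian valuation $v_1$ of rank $1$ and a henselian valuation of smaller rank on $Kv_1$. We have $p(Kv_1(X_1,\dots,X_d))\leq 2^n$ by Corollary~\ref{C:level}, and $p_d(Kv_1)\leq N$ by induction on the rank. Hence $p_d(K)\leq N$.

In general, the valuation ring contains a subfield $k$ mapping isomorphically onto $Kv$, because $v$ is henselian of residue characteristic $0$. Let $f_1,\dots,f_t$ lie in an extension of $K$ of transcendence degree at most $d$. There is a finitely generated subextension $K_1/k$ of $K/k$ such that $\trdeg(K_1(f_1,\dots,f_t)/K_1)\leq d$. Let $K_0$ be the algebraic closure of $K_1$ in $K$. The restriction of $v$ to $K_0$ is henselian of finite rank with residue field $Kv$. So $p_d(K_0)\leq N$, and $f_1^2+\dots+f_t^2$ is a sum of $N$ squares in $K_0(f_1,\dots,f_t)$.
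\end{proof}

The next two corollaries concern situation (N). The first lowers the bound $2^{d+\delta+1}-1$ of \cite[Theorem~0.2~(ii)]{Ben20} and contains Theorem~\ref{T:D}~$(a)$.

\begin{cor}\label{C:noeth}
In situation \textup{(N)}, assume that $d\geq 1$ and that $k(\sqrt{-1})$ has cohomological $2$-dimension at most $\delta$. Then $p(F)\leq 2^{d+\delta}+1$.
\end{cor}
\begin{proof}
We have $s_j(k)\leq p_j(k)\leq 2^{j+\delta}$ for all $j$, by \cite[Prop.~1.2]{BDGMZ}. Apply Corollary~\ref{C:pyth} with $n=d+\delta$ and $N=2^n+1$.
\end{proof}

\begin{cor}\label{C:power}
Let $k$ be a real field and $1\leq d\leq n$. If $p(k(X_1,\dots,X_d))\leq 2^n$, then $p(k(\!(t_0,\dots,t_d)\!))\leq 2^n$. In particular, $p(\qq(\!(t_0,\dots,t_d)\!))\leq 2^{d+1}$ for $d\geq 2$.
\end{cor}
\begin{proof}
Let $A=k[\![t_0,\dots,t_d]\!]$ and let $F$ be its fraction field, which is real. By Proposition~\ref{P:Pfister} we have $s_{d-1}(k)\leq 2^{n-1}$, so \eqref{E:hyp} holds.

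Let $w\in\Omega(F)$. As $A$ is regular, Abhyankar's ruledness theorem \cite[Prop.~3]{Abh56} gives $Fw\simeq E(X)$ for an extension $E/k$ of transcendence degree $d-1$. If $E$ is real, then $p(F^w)=p(E(X))\leq 2^n$, by Propositions~\ref{P:residue} and~\ref{P:Pfister}. Otherwise $p(F^w)\leq s(E)+1\leq 2^n$. So Theorem~\ref{T:pyth} applies with $N=2^n$.

For $k=\qq$ and $d\geq 2$, the hypothesis holds with $n=d+1$, by Jannsen's theorem \cite[Cor.~0.7]{Jan16}.
\end{proof}

\begin{ex}
Let $K$ carry a henselian valuation whose residue field is a number field. Jannsen's theorem and Corollary~\ref{C:level} yield $p(K(X_1,\dots,X_d))\leq 2^{d+1}$ for all $d\geq 2$.
\end{ex}

\section{A Wu relation over fields with two orderings}\label{S:Wu}

In this section, $k$ is a real field with $|\mg{k}/k^{\times 2}|=4$ such that $L=k(\sqrt{-1})$ has absolute Galois group $\zz_2$. We write $\sigma$ for the generator of $\mathrm{Gal}(L/k)$, and a bar denotes base change to an algebraic closure. We will prove the following.

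\begin{thm}\label{T:Wu}
Let $F/k$ be a nonreal, finitely generated, regular extension of transcendence degree $d\geq 1$. Then $s(F)\leq 2^d$.
\end{thm}

The guiding idea is that a smooth projective model of $F$ behaves like a closed manifold of dimension $2d+1$, whose Wu class in degree $d+1$ vanishes. At the generic point, that class is $\omega^{d+1}$.

For a $k$-variety $U$, there is an exact sequence
\begin{equation}\label{E:les}
\dots\to H^i(U)\xrightarrow{\ \res\ }H^i(U_L)\xrightarrow{\ \cores\ }H^i(U)\xrightarrow{\ \omega\ }H^{i+1}(U)\to\cdots.
\end{equation}
Let $C=H^*(k)$. The group $H^i(L)$ has order $2$ for $i\leq 1$ and is zero otherwise. As $k$ has four square classes, $\res\colon C\to H^*(L)$ is surjective. By \eqref{E:les}, $\omega$ is therefore a non-zero-divisor of $C$, and $C/\omega C\simeq H^*(L)$. In particular, the ring $C$ is generated in degree $1$.

\begin{lem}\label{L:duality}
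Let $X$ be a smooth, projective, geometrically connected $k$-variety of dimension $d$, all of whose points have nonreal residue fields.
\begin{enumerate}[$(a)$]
\item The class $\omega$ is nilpotent in $H^*(X)$.
\item One has $H^i(X)=0$ for $i>2d+1$, and $\cores\colon H^{2d+1}(X_L)\to H^{2d+1}(X)$ is an isomorphism of groups of order $2$.
\item Let $U\subseteq X$ be a dense affine open subset and $y\in H^{d+1}(U)$. If $xy=0$ in $H^{2d+1}(X)$ for all $x\in H^d_c(U)$, then $y=0$.
\end{enumerate}
\end{lem}
\begin{proof}
$(a)$ By Proposition~\ref{P:symbol}, each nonempty reduced closed subscheme of $X$ has a nonempty open subset on which some power of $\omega$ vanishes. The claim follows by Lemma~\ref{L:cup} and noetherian induction.

$(b)$ Let $i>2d+1$. Then $H^i(X_L)=0$, so multiplication by $\omega$ is injective on $H^i(X)$. By $(a)$, it follows that $H^i(X)=0$. Hence $\cores$ is surjective in degree $2d+1$. Its source is $H^1(L,H^{2d}(\overline X))=\zz/2$. Its kernel is the image of $\res$, which by surjectivity is the image of $\res\circ\cores=1+\sigma$, hence zero.

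$(c)$ As $U$ is affine and smooth, $H^i(\overline U)=0$ for $i>d$ and $H^i_c(\overline U)=0$ for $i<d$. Thus
\[H^{d+1}(U_L)=H^1(L,H^d(\overline U)),\qquad H^d_c(U_L)=H^0(L,H^d_c(\overline U)),\]
and $H^d_c(U)=H^d_c(U_L)^\sigma$. For a finite module over the group $\zz_2$, the first cohomology is the module of coinvariants. So, by Poincar\'e duality, the cup product pairing of the two displayed groups into $H^{2d+1}(X_L)=\zz/2$ is perfect. It is also $\sigma$-invariant.

Since $H^i(U_L)=0$ for $i>d+1$, the argument in $(b)$ shows that $y=\cores(y')$ for some $y'\in H^{d+1}(U_L)$. For $x\in H^d_c(U)$ we have $\cores(\res(x)y')=xy=0$, whence $\res(x)y'=0$ by $(b)$. So $y'$ is orthogonal to the kernel of $1+\sigma$, and hence it lies in the image of $1+\sigma$. Therefore $y=\cores(y')=0$.
\end{proof}

We use the Steenrod squares in \'etale cohomology, with or without supports, as set up in \cite[Sect.~2]{Ben22}. They have the same formal properties as in topology. Write $\Sq=\sum_i\Sq^i$. For $a\in\mg{k}$ we have $\Sq(a)=(a)+(a)^2=(1+\omega)(a)$. Hence the Cartan formula gives
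\begin{equation}\label{E:SqC}
\Sq(c)=(1+\omega)^ic\qquad\text{for }c\in H^i(k).
\end{equation}
For a vector bundle $\mc{E}$ of rank $r$, set $\w(\mc{E})=\sum_i(1+\omega)^{r-i}c_i(\mc{E})$, where the $c_i$ are the Chern classes modulo $2$. This class is multiplicative in exact sequences. For a smooth variety $X$, let $\w(X)=\w(T_X)$. The relative Wu theorem \cite[Lemma~2.4 and Theorem~2.5]{Ben22} states that, for a morphism $g\colon X\to X'$ of smooth projective $k$-varieties,
\begin{equation}\label{E:Wu}
\Sq(g_*x)=g_*\big(\Sq(x)\,\w(X)^{-1}\,g^*\w(X')\big)\qquad\text{for }x\in H^*(X).
\end{equation}
If $g$ is a closed immersion, \eqref{E:Wu} already holds in cohomology with supports in $X$. Indeed, deformation to the normal cone reduces this to the zero section of a vector bundle $\mc{E}$. There it follows from the Cartan formula, since $\Sq$ multiplies the Thom class by $\w(\mc{E})$.

The ordinary pushforward to $\Spec k$ does not detect $H^{2d+1}(X)$. The next proposition provides a substitute that does.

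\begin{prop}\label{P:trace}
Let $Q\subseteq P=\pp^M_k$ be the quadric $\sum T_i^2=0$, with $M\geq 2$. Let $X$ be a smooth, projective, geometrically connected $k$-variety of dimension $d$ with a morphism $g\colon X\to Q$. Let $e$ be a sufficiently large power of $2$, and set $\nu=\omega^e$. There is a $C$-linear map $\Lambda\colon H^*(X)\to C/\nu C$ of degree $e-2d-1$ which is injective on $H^{2d+1}(X)$ and satisfies
\[\Sq\Lambda(x)=\Lambda\big(\Sq(x)\,\w(X)^{-1}\big)\qquad\text{for all }x\in H^*(X).\]
\end{prop}
\begin{proof}
By Lemma~\ref{L:duality}, we may take $e$ so large that $\nu=0$ on $Q$. As $\Sq(\nu)=\nu(1+\nu)$, the operation $\Sq$ is well defined modulo $\nu$.

We have $H^*(P)=C[h]/(h^{M+1})$, where $h$ is the hyperplane class. Let $W=P\setminus Q$, and let $\eta\in H^1(W)$ be the class of the double cover of $W$ by the affine quadric $\sum T_i^2=1$. Over the complex numbers, this cover is homotopy equivalent to the double cover of real projective $M$-space by the sphere. So $1,\eta,\dots,\eta^M$ form a basis of $H^*(\overline W)$. By the Leray--Hirsch theorem, $H^*(W)$ is a free $C$-module. Thus multiplication by $\nu$ is injective on $H^*(P)$ and on $H^*(W)$, while it is zero on $H^*(Q)$. The Gysin sequence therefore reduces to
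\[0\to H^*(P)\to H^*(W)\xrightarrow{\ \partial\ }H^{*-1}(Q)\to 0.\]

For $z\in H^*(Q)$, choose $\zeta\in H^*(W)$ with $\partial\zeta=z$. Then $\nu\zeta\in H^*(P)$, and its class
\[\lambda(z)\in H^*(P)/\nu H^*(P)\]
depends only on $z$. The map $\lambda$ is $H^*(P)$-linear of degree $e+1$. It is injective, because multiplication by $\nu$ is injective on $H^*(W)$.

We have $\Sq(\nu\zeta)=\nu(1+\nu)\Sq(\zeta)\equiv\nu\Sq(\zeta)$ modulo $\nu H^*(P)$. Moreover, $\Sq$ commutes with the boundary map from $H^*(W)$ to cohomology with supports in $Q$. So \eqref{E:Wu} with supports yields
\begin{equation}\label{E:lambda}
\Sq\lambda(z)=\w(P)\,\lambda\big(\Sq(z)\,\w(Q)^{-1}\big).
\end{equation}

Let $\pi\colon P\to\Spec k$ be the structure map, and set $\Lambda=\pi_*\circ\lambda\circ g_*$. This map is $C$-linear of degree $2(M-1-d)+(e+1)-2M=e-2d-1$. The formula for $\Sq\Lambda$ follows by combining \eqref{E:Wu} for $\pi$, then \eqref{E:lambda}, then \eqref{E:Wu} for $g$.

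Finally, $g_*\colon H^{2d+1}(X)\to H^{2M-1}(Q)$ is bijective. Indeed, it is so over $L$, and it commutes with the isomorphisms $\cores$ of Lemma~\ref{L:duality}~$(b)$. The nonzero element $z$ of $H^{2M-1}(Q)$ satisfies $hz=0$, for degree reasons. So $\lambda(z)$ is a nonzero element of $(C/\nu C)[h]/(h^{M+1})$ annihilated by $h$. It thus equals $ch^M$ with $c\neq 0$, and $\pi_*\lambda(z)=c\neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Wu}]
As $F$ is nonreal, the quadric $Q$ has an $F$-point for some $M\geq 2$. By resolution of singularities, $F$ is the function field of a variety $X$ as in Proposition~\ref{P:trace}. All points of $X$ have nonreal residue fields, since $X$ maps to $Q$. We take $e>d$.

Let $U\subseteq X$ be a dense affine open subset with trivial tangent bundle. Let $x\in H^d(X)$ come from $H^d_c(U)$. Then $x$ vanishes on $X\setminus U$, and hence so does $\Sq(x)$. On $U$ we have $\w(X)=(1+\omega)^d$. Lemma~\ref{L:cup} therefore gives
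\[\Sq(x)\,\w(X)^{-1}=(1+\omega)^{-d}\Sq(x).\]
The class $\Lambda(x)$ has degree $e-d-1$, and $(1+\omega)^e=1$ in $C/\nu C$. So \eqref{E:SqC} gives $\Sq\Lambda(x)=(1+\omega)^{-d-1}\Lambda(x)$. By Proposition~\ref{P:trace}, we obtain
\[\Lambda(\Sq x)=(1+\omega)^{-1}\Lambda(x)=\sum_{i\geq 0}\Lambda(\omega^ix).\]
In degree $e$ this reads $\Lambda(\Sq^{d+1}x)=\Lambda(\omega^{d+1}x)$. But $\Sq^{d+1}x=0$, because $x$ has degree $d$. As $\Lambda$ is injective on $H^{2d+1}(X)$, it follows that $\omega^{d+1}x=0$.

Since this holds for all such $x$, Lemma~\ref{L:duality}~$(c)$ shows that $\omega^{d+1}=0$ in $H^{d+1}(U)$. Hence $s(F)\leq 2^d$, by Proposition~\ref{P:symbol}.
\end{proof}

\section{Hereditarily pythagorean fields}

As in \cite{BDGMZ}, a hereditarily pythagorean field is called \emph{hereditarily euclidean} if it has two square classes, and \emph{hereditarily half-euclidean} if it has four. We need the following facts.
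\begin{itemize}
\item A hereditarily euclidean field $k$ satisfies $p_d(k)\leq 2^d$ for all $d$ \cite[Cor.~6.9]{BDGMZ}.
\item If $k$ is hereditarily half-euclidean, then so are its finite real extensions, while its finite nonreal extensions contain $\sqrt{-1}$ and have two square classes (Becker; see \cite[Theorem~6.4 and Prop.~6.5]{BDGMZ}).
\item Every hereditarily pythagorean field has a henselian valuation whose residue field is of one of these two types (Br\"ocker \cite[Prop.~3.5]{Bro76}; see \cite[Theorem~6.12]{BDGMZ}).
\end{itemize}

\begin{prop}\label{P:half}
If $k$ is hereditarily half-euclidean, then $s_d(k)\leq 2^d$ for all $d\in\nat$.
\end{prop}
\begin{proof}
Let $F/k$ be nonreal and finitely generated of transcendence degree $d$. If the algebraic closure of $k$ in $F$ is nonreal, then $s(F)=1$. Otherwise $d\geq 1$, and after replacing $k$ by that closure we may assume that $F/k$ is regular.

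Let $k'$ be the fixed field of a Sylow $2$-subgroup of the absolute Galois group of $k$. It is a directed union of extensions of odd degree. Such extensions are real and induce injections on square classes. Hence $k'$ is real with four square classes, and $k'(\sqrt{-1})$ has two. The absolute Galois group of $k'(\sqrt{-1})$ is thus a nontrivial procyclic pro-$2$ group. It is torsion-free by the Artin--Schreier Theorem, so it is isomorphic to $\zz_2$.

Theorem~\ref{T:Wu} now gives $s(F\otimes_kk')\leq 2^d$. By Springer's theorem on extensions of odd degree, $s(F)=s(F\otimes_kk')$.
\end{proof}

\begin{thm}\label{T:hp}
Let $K$ be hereditarily pythagorean and $d\geq 1$. Then
\[s_d(K)\leq 2^d,\qquad p(K(X_1,\dots,X_d))\leq 2^d,\qquad p_d(K)\leq 2^{d+1}-1.\]
If $K$ has a henselian valuation with hereditarily euclidean residue field, then $p_d(K)\leq 2^d+1$.
\end{thm}
\begin{proof}
Let $v$ be a valuation as in Br\"ocker's theorem. For all $j\in\nat$ we have $s_j(Kv)\leq 2^j$, by the first fact above or by Proposition~\ref{P:half}. Corollary~\ref{C:level} gives $s_j(K)\leq 2^j$. The three inequalities follow, in view of Proposition~\ref{P:Pfister}. The last claim is Theorem~\ref{T:transfer} with $n=d$ and $N=2^d+1$.
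\end{proof}

\begin{rem}\label{R:sharp}
If $p(K(X))\leq 2$, then either $K$ is hereditarily pythagorean, or $\sqrt{-1}\in K$ and all extensions of $K$ have Pythagoras number at most $2$. So Theorem~\ref{T:hp} yields the bounds in Theorem~\ref{T:A}.

Let $K$ be hereditarily pythagorean. Since $p(K(X,Y))\geq 4$ for every real field, we have $p(K(X,Y))=4$. If $K$ is not hereditarily euclidean, then also $p_1(K)=3$. To see this, take $c\in\mg{K}$ such that neither $c$ nor $-c$ is a square, and let $F$ be the function field of the conic $X^2+Y^2+1=0$. As $p(K)=1$, the class $\omega(c)$ differs from $0$ and from $\omega^2$. By Witt's theorem on conics, it does not vanish over $F$. So $c\notin\sos{2}{F}$, although $F$ is nonreal.
\end{rem}

For $d=1$, the bounds $2^{d+1}-1$ and $2^d+1$ in Theorem~\ref{T:hp} coincide. For larger $d$, the smaller bound holds for all nonreal extensions, but we have not proved it for real extensions in general. By Theorem~\ref{T:transfer}, it would hold over all hereditarily pythagorean fields if the following question had a positive answer.

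\begin{qu}
Is $p_d(k)\leq 2^d+1$ for every hereditarily half-euclidean field $k$ and every $d\geq 2$?
\end{qu}

\end{document}
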